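\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Min}{Min}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title{Tits balls and local connectedness of $\CAT(0)$ boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize local connectedness of the visual boundary for all $\CAT(0)$ groups. The boundary is locally connected exactly when the complement of every closed Tits ball of radius less than $\pi$ is path connected.

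For a broad class of relatively hyperbolic $\CAT(0)$ groups we convert this into a criterion about splittings, which contains the theorem of Hruska--Ruane on groups with isolated flats. We also prove that no algorithm decides whether the universal cover of a finite nonpositively curved cube complex has locally connected boundary.
\end{abstract}

\maketitle

\section{Introduction}

The boundary of a one-ended hyperbolic group is locally connected. Bestvina--Mess \cite{BM91} reduced this statement to the absence of cut points, and cut points were later ruled out in \cite{Lev98,Bow99,Swa96}. Boundaries of one-ended $\CAT(0)$ groups have no cut points either \cite{Swe99,PS09}, but they often fail to be locally connected. The group $F_2\times\Z$ is one example, and Mihalik--Ruane found many more among amalgams and HNN extensions \cite{MR99,MR01}.

What, then, is the obstruction in the $\CAT(0)$ setting? This question is recorded as an open problem in \cite{Hos12}. Hruska--Ruane answered it for groups with isolated flats \cite{HR}. Camp--Mihalik answered it for right-angled Coxeter groups containing no $\Z^3$ \cite{CM}, building on \cite{MRT07}; see also \cite{Mu}. Each of these answers relies on the special geometry of the groups concerned.

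Our main theorem applies to every $\CAT(0)$ group. It shows that the role of points in the hyperbolic theory is taken over by balls in the Tits metric. Let $\angle$ denote the angular metric on $\partial X$. Throughout the paper, a \emph{Tits ball} is a set
\[
   B(\xi,\alpha)=\{\,\eta\in\partial X \mid \angle(\xi,\eta)\le\alpha\,\}
   \qquad\text{with } 0\le\alpha<\pi .
\]
All topological terms refer to the cone topology, and a \emph{continuum} is a compact connected set.

\begin{thm}[Locally connected]
\label{thm:Main}
Let an infinite group $G$ act geometrically on a $\CAT(0)$ space $X$. The following are equivalent.
\begin{enumerate}
\item $\partial X$ is locally connected.
\item The complement of every Tits ball in $\partial X$ is path connected.
\item Some $G$--invariant set $\A\subseteq\partial X$ is contained in no Tits ball and has the following property. For every Tits ball $B$, any two points of $\A-B$ lie in a continuum disjoint from $B$.
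\end{enumerate}
\end{thm}

Condition (3) is the one that we check in practice. It asks for no control on the sizes of the continua and no uniformity in $B$.

The theorem identifies which splittings matter. For $H\le G$, let $\Lambda H\subseteq\partial X$ be the limit set of an $H$--orbit. We call $H$ \emph{narrow} if $\Lambda H$ lies in a Tits ball. Splittings are always understood to be nontrivial.

\begin{thm}[Narrow splittings]
\label{thm:Narrow}
Let $G$ act geometrically on a $\CAT(0)$ space $X$. Suppose $G$ contains a rank one isometry and is not virtually cyclic. If $G$ splits over a narrow subgroup, then $\partial X$ is not locally connected.
\end{thm}

The theorems of Mihalik--Ruane use an element that conjugates the edge group into itself. Theorem~\ref{thm:Narrow} needs no such element (see Example~\ref{exmp:Diagonal}). For relatively hyperbolic groups we prove a converse.

\begin{thm}[Relatively hyperbolic]
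\label{thm:RelHyp}
Let a one-ended group $G$ act geometrically on a $\CAT(0)$ space $X$. Suppose $G$ is hyperbolic relative to a family $\PP$ of one-ended proper subgroups, and let $\mathcal{G}$ be the maximal peripheral splitting. Assume that each $P\in\PP$ containing an edge group of $\mathcal{G}$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $P$ acts cocompactly on a closed convex subspace of $X$ whose boundary is locally connected, or
\item[(b)] some edge group of $\mathcal{G}$ is a finite index subgroup of $P$.
\end{enumerate}
Then the following are equivalent.
\begin{enumerate}
\item $\partial X$ is locally connected.
\item $G$ does not split over a narrow subgroup.
\item No edge group of $\mathcal{G}$ is narrow.
\end{enumerate}
\end{thm}

A virtually abelian group $P$ satisfies (a) by the Flat Torus Theorem, and its narrow subgroups are those of infinite index. Thus Theorem~\ref{thm:RelHyp} recovers the local connectedness theorem of \cite{HR}. The following consequence needs neither (a) nor any knowledge of the action on $X$.

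\begin{cor}
\label{cor:FiniteIndex}
Let $G$ be a one-ended $\CAT(0)$ group that is hyperbolic relative to one-ended proper subgroups. Suppose each edge group of the maximal peripheral splitting has finite index in the adjacent peripheral group, as happens if $G$ has Property FA. Then every $\CAT(0)$ boundary of $G$ is locally connected.
\end{cor}

The criterion of Camp--Mihalik can be read off from a finite graph. Our last result shows that nothing of this kind is possible for cube complexes in general.

\begin{thm}[Undecidable]
\label{thm:Undecidable}
There is no algorithm that takes a finite nonpositively curved cube complex with one-ended fundamental group and decides whether its universal cover has locally connected boundary.
\end{thm}

We leave two questions open. We do not prove in general that local connectedness of $\partial X$ depends only on $G$. We also do not know whether ``path connected'' can be weakened to ``connected'' in Theorem~\ref{thm:Main}(2).

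\subsection{Methods of proof}

The arguments of \cite{BM91,MRT07,CM} join two nearby rays by a short path and then push that path to infinity one step at a time. In a hyperbolic space the resulting errors decay exponentially. In the presence of flats, a small angle may be lost at every scale, and these losses need not be summable.

We avoid the iteration altogether. For a given accuracy, we attach to each group element a boundary point that lies almost straight ahead of it, as seen from the basepoint. Only finitely many such points are used up to translation. Condition (3) joins the points attached to adjacent elements by continua. The $\pi$--convergence property of Papasoglu--Swenson \cite{PS09} makes these continua small when the elements are far away. We then string the continua along a geodesic ray. The error in each one is measured from the ray itself, so errors do not accumulate.

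For the converse we magnify the boundary by moving the basepoint along a ray, as in \cite{BM91}. Separation by Tits balls has appeared before in work of Geoghegan--Swenson \cite{GS19}. They showed that a failure of semistability would produce a weak cut point and a separating ball of radius $\pi/2$.

In Theorem~\ref{thm:RelHyp} the edge groups may be badly distorted. We use the ergodic theorem of Karlsson--Margulis \cite{KM99} to find a path in an edge group that converges to a point outside a given Tits ball. Translating a continuum along this path, in the spirit of \cite[\S 9]{HR}, verifies condition (3). Theorem~\ref{thm:Undecidable} uses the Rips construction to encode an unsolvable problem, an idea going back to \cite{Rip82,BMS94}.

\subsection{Organization of the paper}

Section~\ref{sec:Examples} gives examples, and Section~\ref{sec:Background} collects facts about Tits balls. The two directions of Theorem~\ref{thm:Main} are proved in Sections \ref{sec:Sufficient} and~\ref{sec:Necessary}. Theorem~\ref{thm:Narrow} is proved in Section~\ref{sec:Narrow}, and Theorem~\ref{thm:RelHyp} in Section~\ref{sec:RelHyp}. Section~\ref{sec:Undecidable} combines these results to prove Theorem~\ref{thm:Undecidable}.

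\section{Examples of narrow and non-narrow splittings}
\label{sec:Examples}

The examples in this section are not used in the proofs.

\begin{exmp}[Products]
Let $X=Y\times\R$, where $Y$ is $\HH^2$ or a regular tree of valence at least three. For $\xi\in\partial Y$, the complement of $B(\xi,\pi/2)$ is the product of $\partial Y-\{\xi\}$ with an open interval. This set is path connected in the first case and disconnected in the second. Correspondingly, $\partial X$ is a sphere in the first case and is not locally connected in the second.
\end{exmp}

\begin{exmp}[An edge group of infinite index]
Let $\Sigma$ be a closed hyperbolic surface and let $P=\pi_1\Sigma\times\Z$. Let $A\cong\Z^2$ be the subgroup lying over a nonseparating simple closed curve. Amalgamate $P$ along $A$ with the group of a one-cusped orientable hyperbolic $3$--manifold, identifying $A$ with the cusp group. The action of $P$ on $\HH^2\times\R$ can be chosen so that the flat tori match, and the amalgam is then a $\CAT(0)$ group. It is hyperbolic relative to $P$ by \cite{Dah03}, and the amalgam is its maximal peripheral splitting.

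Every point of $\partial(\HH^2\times\R)$ makes an angle $\pi$ with some point of $\Lambda A$. Hence $A$ is not narrow, and the boundary is locally connected by Theorem~\ref{thm:RelHyp}. In contrast with the isolated flats setting, the edge group has infinite index in $P$.
\end{exmp}

\begin{exmp}[An edge group with trivial centralizer]
\label{exmp:Diagonal}
Let $N$ be a compact hyperbolic $3$--manifold with connected, totally geodesic boundary $\Sigma$. Rescale $N$ by $\sqrt2$ and glue it to $\Sigma\times\Sigma$ along the diagonal. The result is nonpositively curved. Its fundamental group $G$ is hyperbolic relative to $\pi_1(\Sigma\times\Sigma)$ and splits over the diagonal subgroup $H$.

Let $\xi$ be a boundary point of the first factor of $\HH^2\times\HH^2$. Every point of $\Lambda H$ makes an angle $\pi/4$ or $3\pi/4$ with $\xi$. So $H$ is narrow, and the boundary is not locally connected by Theorem~\ref{thm:Narrow}. Here $H$ has trivial centralizer in $G$ and is its own normalizer.
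\end{exmp}

\section{The visual boundary and its Tits balls}
\label{sec:Background}

From now on an infinite group $G$ acts geometrically on a $\CAT(0)$ space $X$, which is therefore proper. Our general reference is \cite{BH99}.

Fix a basepoint $o$, and write $|g|=d(o,go)$. For $x\in X$ and $w\in\overline X=X\cup\partial X$, let $\gamma_{x,w}$ be the unit speed geodesic from $x$ to $w$. We abbreviate $\gamma_{o,w}$ to $c_w$. The cone topology on $\partial X$ is induced by the metric
\[
   \delta(\eta,\zeta)=\int_0^\infty d\bigl(c_\eta(t),c_\zeta(t)\bigr)\,e^{-t}\,dt .
\]
Let $\angle_x$ denote the Alexandrov angle at $x$, and let $\overline\angle_x$ denote the comparison angle. We use the following standard facts.

\begin{enumerate}
\item[(F1)] The angle $\overline\angle_x\bigl(\gamma_{x,\xi}(s),\gamma_{x,\eta}(t)\bigr)$ is nondecreasing in $s$ and $t$. It is at least $\angle_x(\xi,\eta)$, and it tends to $\angle(\xi,\eta)$ as $s,t\to\infty$ \cite[II.9.8]{BH99}. Consequently $\angle$ is lower semicontinuous on $\partial X\times\partial X$, and Tits balls are closed.
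\item[(F2)] If $x$ tends to infinity along a ray to $\xi$ or to $\eta$, then $\angle_x(\xi,\eta)$ tends to $\angle(\xi,\eta)$ \cite[II.9.8]{BH99}.
\item[(F3)] The Busemann function $b_\xi$, normalized by $b_\xi(o)=0$, is convex and $1$--Lipschitz. It depends continuously on $\xi$. Along $\gamma_{x,\eta}$ it has initial slope $-\cos\angle_x(\xi,\eta)$ and limiting slope $-\cos\angle(\xi,\eta)$, by the first variation formula and (F2).
\item[(F4)] There is a constant $D$ such that for all $x,y\in X$, some ray starting at $x$ passes within $D$ of $y$ \cite{Ont05,GO07}.
\end{enumerate}
We enlarge $D$ so that every point of $X$ is within $D$ of the orbit $Go$. Let $S$ be the finite set $\{\,s\in G \mid |s|\le 2D+1\,\}$.

\begin{defn}
The \emph{$\epsilon$--shadow} of $g\in G$ is the set
\[
   \Sh_\epsilon(g)=\bigl\{\,\zeta\in\partial X \bigm| d\bigl(c_\zeta(t),c_{go}(t)\bigr)\le\epsilon t \text{ for } 0\le t\le |g| \,\bigr\}.
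\]
\end{defn}

The next lemma is a form of $\pi$--convergence \cite{PS09}.

\begin{lem}
\label{lem:Shadow}
Let $0<\epsilon\le 1$, and let $K\subseteq\partial X$ be a compact set disjoint from $B(\xi,\pi-\epsilon)$. Then $\xi$ has a neighborhood $N$ in $\overline X$ such that
\[
   d\bigl(\gamma_{x,\eta}(t),\gamma_{x,o}(t)\bigr)\le\epsilon t
\]
whenever $x\in N\cap X$, $\eta\in K$, and $0\le t\le d(x,o)$. In particular, if $g^{-1}o\in N$ then $gK\subseteq\Sh_\epsilon(g)$.
\end{lem}

\begin{proof}
By (F1) and compactness of $K$, we may choose $r$ and $N$ so that all $x\in N\cap X$ and $\eta\in K$ satisfy
\[
   d(o,x)>r \quad\text{and}\quad \overline\angle_o\bigl(c_x(r),c_\eta(r)\bigr)>\pi-\epsilon .
\]
For $s\ge r$, the triangle with vertices $o$, $x$, $c_\eta(s)$ then has comparison angle greater than $\pi-\epsilon$ at $o$. So it has comparison angle less than $\epsilon$ at $x$. By the $\CAT(0)$ inequality, the two sides issuing from $x$ are at most $\epsilon t$ apart at time $t$. Now let $s\to\infty$. The last assertion follows by taking $x=g^{-1}o$ and applying $g$.
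\end{proof}

\begin{lem}
\label{lem:NotInBall}
Let $H\le G$, and suppose $c_\xi$ stays a bounded distance from $Ho$. Then no Tits ball $B(\xi,\alpha)$ contains $\Lambda H$. In particular, no Tits ball contains $\partial X$.
\end{lem}

\begin{proof}
Choose $h_n\in H$ with $d\bigl(h_no,c_\xi(n)\bigr)$ bounded. After passing to a subsequence, the geodesics $t\mapsto h_n^{-1}c_\xi(n+t)$ converge to a line. Its ends are $\xi'=\lim h_n^{-1}\xi$ and $\eta=\lim h_n^{-1}o\in\Lambda H$. Since $\angle(\xi',\eta)=\pi$, lower semicontinuity gives $\angle(h_n^{-1}\xi,\eta)>\alpha$ for large $n$. Then $h_n\eta$ lies in $\Lambda H-B(\xi,\alpha)$.
\end{proof}

\section{Building small continua}
\label{sec:Sufficient}

In this section we prove that (3) implies (1) in Theorem~\ref{thm:Main}. Fix a set $\A$ as in (3).

Let $k\ge1$. For each $\xi\in\partial X$ there is a point $a\in\A$ with $\angle(\xi,a)>\pi-1/k$. The same inequality holds for all boundary points near $\xi$. So there are finitely many closed sets $N_{k,i}\subseteq\overline X$, whose interiors cover $\partial X$, and points $a_{k,i}\in\A$ such that
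\begin{equation}
\label{eq:Opposite}
   \angle(\xi,a_{k,i})>\pi-1/k \qquad\text{for all } \xi\in N_{k,i}\cap\partial X .
\end{equation}
For all but finitely many $g\in G$, there is an index $i$ with $g^{-1}o\in N_{k,i}$. Choose one such index and define
\[
   f_k(g)=g\,a_{k,i}.
\]

\begin{lem}
\label{lem:Adjacent}
For each $k$ there is $R_k>0$ with the following property. If $|g|\ge R_k$, $s\in S$, and $l\in\{k,k+1\}$, then $f_k(g)$ and $f_l(gs)$ are defined and lie in a continuum contained in $\Sh_{1/k}(g)$.
\end{lem}

\begin{proof}
Suppose the conclusion fails for a sequence $g_n$ with $|g_n|\to\infty$. Passing to a subsequence, we may assume that $s$ and $l$ are constant, that
\[
   f_k(g_n)=g_na_{k,i} \quad\text{and}\quad f_l(g_ns)=g_ns\,a_{l,j}
\]
for fixed $i$ and $j$, and that $g_n^{-1}o$ converges to a point $\xi\in\partial X$.

Since the sets $N_{k,i}$ and $N_{l,j}$ are closed, we have $\xi\in N_{k,i}$ and $s^{-1}\xi\in N_{l,j}$. By \eqref{eq:Opposite}, the points $a_{k,i}$ and $s\,a_{l,j}$ of $\A$ both lie outside $B(\xi,\pi-1/k)$. By hypothesis they lie in a continuum $K$ disjoint from this ball. Lemma~\ref{lem:Shadow} gives $g_nK\subseteq\Sh_{1/k}(g_n)$ for large $n$. As $g_nK$ contains $f_k(g_n)$ and $f_l(g_ns)$, we have a contradiction.
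\end{proof}

For $n>D$, set
\[
   \theta_n=\frac{2D}{n-D}+\int_{n-D}^\infty 2te^{-t}\,dt ,
\]
which decreases to zero. Suppose $d\bigl(go,c_\eta(n)\bigr)\le D$. By convexity of the metric, $c_{go}(t)$ and $c_\eta(t)$ are at most $2Dt/(n-D)$ apart for $t\le n-D$. Therefore
\begin{equation}
\label{eq:ShadowSize}
   \delta(\eta,\zeta)\le\epsilon+\theta_n \qquad\text{for all } \zeta\in\Sh_\epsilon(g).
\end{equation}

\begin{lem}
\label{lem:AlongRay}
Let $n\ge R_k+D$ be an integer, and suppose $d\bigl(go,c_\eta(n)\bigr)\le D$. Then $\eta$ and $f_k(g)$ lie in a continuum contained in the closed $\delta$--ball of radius $1/k+\theta_n$ about $\eta$.
\end{lem}

\begin{proof}
For $m\ge n$, choose $g_m\in G$ with $d\bigl(g_mo,c_\eta(m)\bigr)\le D$, taking $g_n=g$. Then $g_m^{-1}g_{m+1}\in S$ and $|g_m|\ge m-D$. Choose integers $k_m\to\infty$ such that $k_n=k$, each difference $k_{m+1}-k_m$ is $0$ or $1$, and $m\ge R_{k_m}+D$.

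Lemma~\ref{lem:Adjacent} provides a continuum $K_m\subseteq\Sh_{1/k_m}(g_m)$ containing $f_{k_m}(g_m)$ and $f_{k_{m+1}}(g_{m+1})$. Consecutive sets $K_m$ intersect. By \eqref{eq:ShadowSize}, the set $K_m$ lies within $1/k_m+\theta_m$ of $\eta$, and these numbers decrease to zero. Hence $\{\eta\}\cup\bigcup_m K_m$ is the required continuum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}, $(3)\Rightarrow(1)$]
Fix $\eta\in\partial X$, an integer $k\ge1$, and an integer $n\ge R_k+D$. Let $V$ be the neighborhood of $\eta$ consisting of all $\eta'$ with $d\bigl(c_\eta(n),c_{\eta'}(n)\bigr)<1$. Given $\eta'\in V$, choose $g,g'\in G$ with $go$ within $D$ of $c_\eta(n)$ and $g'o$ within $D$ of $c_{\eta'}(n)$. Then $g^{-1}g'\in S$.

Lemma~\ref{lem:AlongRay} joins $\eta$ to $f_k(g)$ and $\eta'$ to $f_k(g')$. Lemma~\ref{lem:Adjacent} joins $f_k(g)$ to $f_k(g')$. By \eqref{eq:ShadowSize}, the union of these three continua lies within $3(1/k+\theta_n)$ of $\eta$. Taking the union over all $\eta'\in V$, we obtain a connected neighborhood of $\eta$ obeying the same bound.

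Thus every point has arbitrarily small connected neighborhoods, and $\partial X$ is locally connected.
\end{proof}

\section{Complements of Tits balls}
\label{sec:Necessary}

In this section we assume that $\partial X$ is locally connected, and we complete the proof of Theorem~\ref{thm:Main}. The first step uses cocompactness to make local connectedness uniform over all basepoints.

\begin{lem}
\label{lem:Uniform}
For $0\le\alpha<\beta<\pi$ there is $R\ge1$ with the following property. Suppose $x\in X$ and $\xi,\eta,\eta'\in\partial X$ satisfy
\[
   \angle_x(\xi,\eta)\ge\beta \quad\text{and}\quad d\bigl(\gamma_{x,\eta}(R),\gamma_{x,\eta'}(R)\bigr)\le1 .
\]
Then $\eta$ and $\eta'$ lie in the same component of $\partial X-B(\xi,\alpha)$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $x_n,\xi_n,\eta_n,\eta'_n$ with $R=n$. After translating by $G$ and passing to a subsequence, we may assume $x_n\to x$, $\xi_n\to\xi$, and $\eta_n\to\eta$. Then $\eta'_n\to\eta$ as well.

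By continuity, $\overline\angle_x\bigl(\gamma_{x,\xi}(1),\gamma_{x,\eta}(1)\bigr)\ge\beta$, so $\angle(\xi,\eta)>\alpha$. Lower semicontinuity and local connectedness give a connected neighborhood of $\eta$ that misses $B(\xi_n,\alpha)$ for all large $n$. This neighborhood eventually contains both $\eta_n$ and $\eta'_n$, a contradiction.
\end{proof}

\begin{lem}
\label{lem:Climb}
On each component $O$ of $\partial X-B(\xi,\alpha)$, the function $\angle(\xi,\cdot)$ has supremum $\pi$.
\end{lem}

\begin{proof}
Write $b=b_\xi$. We first claim that for each $z\in X$ and $L>0$ there is $y\in X$ with
\begin{equation}
\label{eq:Extend}
   d(z,y)\le L+D \quad\text{and}\quad b(y)\ge b(z)+L-D-1 .
\end{equation}
By (F4), some ray $c$ starting at $\gamma_{z,\xi}(n)$ passes within $D$ of $z$, at a time $t_0\le n+D$. The function $b\circ c$ increases by at least $n-D$ on $[0,t_0]$. By convexity, its slope after time $t_0$ is at least $(n-D)/(n+D)$. For large $n$, the point $y=c(t_0+L)$ satisfies \eqref{eq:Extend}.

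Now suppose the supremum is $\beta<\pi$. Since $\beta>\alpha\ge0$, the number $\mu=-\cos\beta$ satisfies $|\mu|<1$. Fix $\beta_0$ with $\alpha<\beta_0<\beta$, and let $R$ be given by Lemma~\ref{lem:Uniform} for $\alpha$ and $\beta_0$. Set
\[
   \tau=\frac1{4R} \quad\text{and}\quad \kappa=\frac{\tau\,(1-|\mu|)}{2}.
\]
By the definition of $\beta$ and (F2), there are $\eta\in O$ and $x\in X$ with
\[
   \angle_x(\xi,\eta)\ge\beta_0 \quad\text{and}\quad -\cos\angle_x(\xi,\eta)\ge\mu-\kappa .
\]

Let $t$ be large and put $z=\gamma_{x,\eta}(t)$. By (F3), we have $b(z)-b(x)\ge(\mu-\kappa)t$. Choose $y$ as in \eqref{eq:Extend} with $L=\tau t$. By (F4), there is a point $y'=\gamma_{x,\eta'}(t')$ within $D$ of $y$, for some $\eta'\in\partial X$. Both $d(z,y')$ and $|t'-t|$ are at most $\tau t+2D$. Therefore
\[
   b(y')-b(x)-\mu t' \ \ge\ \bigl(-\kappa+\tau-|\mu|\tau\bigr)t-4D-1 \ =\ \kappa t-4D-1 ,
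\]
which is positive for large $t$. By convexity, the limiting slope of $b$ along $\gamma_{x,\eta'}$ exceeds $\mu$. In other words, $\angle(\xi,\eta')>\beta$.

On the other hand, $\gamma_{x,\eta}(t)$ and $\gamma_{x,\eta'}(t)$ are at most $2\tau t+4D$ apart. At time $R$ the two rays are thus at most $R(2\tau+4D/t)$ apart, which is less than $1$ for large $t$. Lemma~\ref{lem:Uniform} gives $\eta'\in O$. This contradicts the definition of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}, $(1)\Rightarrow(2)\Rightarrow(3)$]
Let $B=B(\xi,\alpha)$. Fix $\beta$ with $\alpha<\beta<\pi$, let $R$ be given by Lemma~\ref{lem:Uniform}, and choose a positive $\epsilon<\min\{\pi-\beta,\,1/(2R)\}$. By Lemma~\ref{lem:Climb}, any two components of $\partial X-B$ contain points $\eta$ and $\eta'$ outside $B(\xi,\pi-\epsilon)$.

Let $x=c_\xi(n)$ with $n$ large. By (F2) we have $\angle_x(\xi,\eta)\ge\beta$. Lemma~\ref{lem:Shadow}, applied to $K=\{\eta,\eta'\}$, gives
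\[
   d\bigl(\gamma_{x,\eta}(R),\gamma_{x,\eta'}(R)\bigr)\le2\epsilon R\le1 .
\]
By Lemma~\ref{lem:Uniform}, the two components coincide. So $\partial X-B$ is a connected open subset of a locally connected compact metric space, and any such set is path connected. This proves (2).

Finally, (2) implies (3) with $\A=\partial X$, by Lemma~\ref{lem:NotInBall}.
\end{proof}

\section{Splittings over narrow subgroups}
\label{sec:Narrow}

A hyperbolic isometry $\rho$ has \emph{rank one} if none of its axes bounds a flat half-plane. In that case each endpoint $\rho^{\pm}$ of an axis is \emph{Tits isolated}, meaning that it makes an angle $\pi$ with every other boundary point \cite[III.3]{Bal95}. If $G$ contains a rank one isometry and is not virtually cyclic, then it contains two with no common endpoint \cite{BF09,Ham09}.

\begin{proof}[Proof of Theorem~\ref{thm:Narrow}]
Let $G$ act minimally and without inversions on a tree $T$. Let $e$ be an edge whose stabilizer $H$ satisfies $\Lambda H\subseteq B=B(\xi,\alpha)$. By Theorem~\ref{thm:Main}, it is enough to show that $\partial X-B$ is disconnected.

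Let $T_1$ and $T_2$ be the two half-trees determined by $e$. Fix a vertex $v$, put $G_i=\{\,g\mid gv\in T_i\,\}$, and let $\Lambda_i$ be the limit set of $G_io$. The closed sets $\Lambda_1$ and $\Lambda_2$ cover $\partial X$.

We claim that $\Lambda_1\cap\Lambda_2\subseteq\Lambda H$. Suppose $x_n\in G_1o$ and $y_n\in G_2o$ both converge to $\eta$. Choose $r_n\to\infty$ with $d\bigl(c_{x_n}(r_n),c_{y_n}(r_n)\bigr)\le1$. The piecewise geodesic paths through $x_n$, $c_{x_n}(r_n)$, $c_{y_n}(r_n)$, $y_n$ converge uniformly to $\eta$. Following the $n$th path by orbit points, we find $g_n\in G_1$ and $s_n\in S$ such that $g_ns_n\in G_2$ and $g_no$ is within $D$ of the path.

The edge $g_n^{-1}e$ lies on the segment $[v,s_nv]$, so it takes only finitely many values. Hence the $g_n$ lie in finitely many right cosets of $H$, and $g_no$ stays a bounded distance from $Ho$. Since $g_no\to\eta$, the claim follows.

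Thus $\partial X-B$ is the disjoint union of the relatively closed sets $\Lambda_1-B$ and $\Lambda_2-B$. It remains to see that both are nonempty. Suppose, say, that $\Lambda_1\subseteq B$. By minimality, some $t\in G$ translates along an axis through $e$ with $T_1\subset tT_1$. The half-trees $t^nT_1$ increase and exhaust $T$. Every end of $T$, apart from the attracting end of $t$, is an end of one of them.

Let $\rho\in G$ have rank one. Whether $\rho$ is elliptic or hyperbolic on $T$, one of the sequences $(\rho^kv)_{k\ge0}$ and $(\rho^{-k}v)_{k\ge0}$ lies in some $t^nT_1$. So an endpoint of $\rho$ lies in $t^n\Lambda_1\subseteq t^nB$. As this endpoint is Tits isolated, we get $\Lambda_1=B=\{\xi\}$. The inclusion $\Lambda_1\subseteq t\Lambda_1$ now gives $t\xi=\xi$, so the endpoint is $\xi$. We have shown that $\xi$ is an endpoint of every rank one element of $G$, which is impossible.
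\end{proof}

\section{Relatively hyperbolic groups}
\label{sec:RelHyp}

\subsection{Paths in subgroups that are not narrow}

A sequence $(g_n)$ in $G$ has \emph{bounded steps} if the elements $g_n^{-1}g_{n+1}$ lie in a finite set. Our first lemma does not involve relative hyperbolicity. It relies on the following result.

\begin{thm}[\cite{KM99}]
\label{thm:KM}
Let $\phi$ be an ergodic measure preserving transformation of a probability space $\Omega$. Let $s\colon\Omega\to G$ be measurable with finite image, and put
\[
   u_n=s(\omega)\,s(\phi\omega)\cdots s(\phi^{n-1}\omega).
\]
Then $|u_n|/n$ converges almost surely to a constant $A$. If $A>0$, then almost surely there is a ray $c$ from $o$ with $d\bigl(u_no,c(An)\bigr)/n\to0$.
\end{thm}

\begin{lem}
\label{lem:Escape}
Suppose $H\le G$ is not narrow. For every Tits ball $B$, there is a sequence $(g_n)$ in $H$ with bounded steps such that $g_no$ converges to a point of $\partial X-B$.
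\end{lem}

\begin{proof}
Let $B=B(\xi,\alpha)$, and fix $\lambda\in(0,1)$ with $\lambda>-\cos\alpha$. We claim that for each $\zeta\in\partial X$, some $s\in H$ satisfies
\begin{equation}
\label{eq:Step}
   b_\zeta(so)\ge\lambda|s|+1 .
\end{equation}
Since $H$ is not narrow, there are $\eta\in\Lambda H$ and $\lambda'>\lambda$ with $-\cos\angle(\zeta,\eta)>\lambda'$. By (F3), we have $b_\zeta\bigl(c_\eta(r)\bigr)>\lambda'r$ for some $r$. Choose $h_n\in H$ with $h_no\to\eta$. For large $n$ the same inequality holds with $c_{h_no}$ in place of $c_\eta$, and convexity gives $b_\zeta(h_no)\ge\lambda'|h_n|$.

So \eqref{eq:Step} holds with strict inequality for $s=h_n$ and $n$ large. By compactness of $\partial X$, the element $s$ can always be chosen from one finite set $F\subseteq H$.

Let $\Omega$ be the set of sequences $(\zeta,s_0,s_1,\dots)$ with $\zeta\in\overline{H\xi}$ and $s_n\in F$ that have the following property: writing $u_n=s_0\cdots s_{n-1}$, each pair $(u_n^{-1}\zeta,s_n)$ satisfies \eqref{eq:Step}. Then $\Omega$ is nonempty and compact. It is mapped into itself by the continuous map
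\[
   \phi(\zeta,s_0,s_1,\dots)=(s_0^{-1}\zeta,s_1,s_2,\dots).
\]
Hence $\Omega$ carries an ergodic $\phi$--invariant probability measure.

Summing \eqref{eq:Step} gives $b_\zeta(u_no)\ge\lambda|u_n|+n$ at every point of $\Omega$. In particular $|u_n|\ge n$. By Theorem~\ref{thm:KM}, at some point of $\Omega$ the sequence $u_no$ sublinearly tracks a ray $c_\eta$, and so converges to $\eta$. The limiting slope of $b_\zeta$ along $c_\eta$ is at least $\lambda$. Therefore $\angle(\zeta,\eta)>\alpha$.

Since $\zeta\in\overline{H\xi}$, lower semicontinuity provides $h\in H$ with $\angle(h\xi,\eta)>\alpha$. The sequence $g_n=h^{-1}u_n$ has bounded steps, and $g_no\to h^{-1}\eta\notin B$.
\end{proof}

\subsection{The Bowditch boundary}

For the rest of this section, $G$ is one-ended and hyperbolic relative to a conjugation invariant family $\PP$ of one-ended proper subgroups. Let $M$ be the Bowditch boundary. Each point of $M$ is either a conical limit point or one of the countably many parabolic points. Every $G$--orbit is dense in $M$.

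\begin{thm}[\cite{Tra13}]
\label{thm:Tran}
There is a $G$--equivariant continuous surjection $q\colon\partial X\to M$. The fiber over the fixed point of $P\in\PP$ is $\Lambda P$, and all other fibers are single points.
\end{thm}

Each $\Lambda P$ is connected because $P$ is one-ended. Hence the preimage under $q$ of a continuum is a continuum. Geodesics joining points of $Po$ stay in a uniform neighborhood of $Po$ by \cite[Lemma~4.15]{DS05}. The same is then true of the rays $c_\eta$ with $\eta\in\Lambda P$.

The next theorem is due to Bowditch \cite{Bow01} under additional hypotheses on $\PP$.

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{DH}}]
\label{thm:CutTree}
The space $M$ is connected and locally connected, and all of its cut points are parabolic. Call a maximal nontrivial subcontinuum that is not separated by any cut point of $M$ a \emph{block}. No block has a cut point of its own. The graph whose vertices are the blocks and the cut points, with edges given by containment, is a tree on which $G$ acts minimally.
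\end{thm}

This tree is the Bass--Serre tree of the maximal peripheral splitting $\mathcal{G}$.

\begin{lem}
\label{lem:EdgeComponent}
Let $p$ be a cut point of $M$. The stabilizer of each edge at $p$ preserves some component of $M-\{p\}$. Every component is preserved by the stabilizer of some edge at $p$.
\end{lem}

\begin{proof}
If $C$ is a block containing $p$, then $C-\{p\}$ is connected. The stabilizer of the edge $(p,C)$ preserves the component containing it.

Conversely, a component $U$ is open. Since orbits are dense, $U$ meets some block $C'$. Let $C$ be the first block on the path in the tree from $p$ to $C'$. The later blocks on this path do not contain $p$. Together with $C-\{p\}$ they form a connected set that misses $p$ and meets $U$. Hence $C-\{p\}\subseteq U$.
\end{proof}

\begin{lem}
\label{lem:TitsFiber}
If $\angle(\eta,\zeta)<\pi$, then $q(\eta)=q(\zeta)$.
\end{lem}

\begin{proof}
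The points $\eta$ and $\zeta$ are joined by a geodesic $\sigma$ of the angular metric \cite[II.9.13]{BH99}. By (F1) we have $\delta\le\angle$, so every translate $g\sigma$ is $1$--Lipschitz with respect to $\delta$.

If $q\circ\sigma$ is not constant, its image is uncountable and so contains a conical limit point $m=q\sigma(t_0)$. The fiber over $m$ is a single point, so $q\sigma(t)\ne m$ for $t\ne t_0$. Choose $g_n\in G$ and distinct points $m_0,m_1\in M$ such that $g_nm\to m_0$ and $g_nm'\to m_1$ for all $m'\ne m$.

By the Arzel\`a--Ascoli theorem, a subsequence of the paths $g_n\sigma$ converges to a path $\sigma_\infty$. The continuous map $q\circ\sigma_\infty$ takes the value $m_0$ at $t_0$ and the value $m_1$ everywhere else, which is absurd.
\end{proof}

In particular, a Tits ball is either a single point or is contained in some $\Lambda P$.

\begin{lem}
\label{lem:Chain}
Let $P\in\PP$ fix $p\in M$, and let $E\le P$ preserve a component $U$ of $M-\{p\}$. Suppose $(g_n)$ is a sequence in $E$ with bounded steps and $g_no\to\eta\in\partial X$. Then some continuum in $q^{-1}(U)\cup\{\eta\}$ contains $\eta$ and meets $q^{-1}(U)$.
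\end{lem}

\begin{proof}
Fix $u\in q^{-1}(U)$. Since $U$ is path connected, there is a continuum $K\subseteq q^{-1}(U)$ containing $u$ and the finitely many points $g_n^{-1}g_{n+1}u$. Consecutive translates $g_nK$ intersect, and all of them lie in $q^{-1}(U)$.

Every accumulation point of the sequence $g_n^{-1}o$ lies in $\Lambda P$. By Lemma~\ref{lem:TitsFiber}, it makes an angle $\pi$ with every point of $K$. Lemma~\ref{lem:Shadow} then shows that for each $\epsilon>0$ we have $g_nK\subseteq\Sh_\epsilon(g_n)$ for all large $n$. So the sets $g_nK$ converge to $\eta$, and $\{\eta\}\cup\bigcup_ng_nK$ is the desired continuum.
\end{proof}

\subsection{The splitting criterion}

Let $\A\subseteq\partial X$ be the preimage of the set of conical limit points. It is an infinite $G$--invariant set. Its points are Tits isolated by Lemma~\ref{lem:TitsFiber}, so it lies in no Tits ball.

If $\rho\in G$ acts loxodromically on $M$, then the endpoints of its axis in $X$ belong to $\A$. Hence $\rho$ has rank one, and Theorem~\ref{thm:Narrow} applies to $G$.

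\begin{proof}[Proof of Theorem~\ref{thm:RelHyp}]
Theorem~\ref{thm:Narrow} shows that (1) implies (2). Since $G$ splits over each edge group of $\mathcal{G}$, (2) implies (3).

Assume (3). We verify condition (3) of Theorem~\ref{thm:Main} for $\A$. Let $B=B(\xi,\alpha)$ and $p=q(\xi)$. Say that two points are \emph{joined} if they lie in a continuum disjoint from $B$. This is an equivalence relation on $\partial X-B$.

By Lemma~\ref{lem:TitsFiber}, we have $B\subseteq q^{-1}(p)$. Each point of $\A-B$ lies in $q^{-1}(U)$ for some component $U$ of $M-\{p\}$. Any two points of $q^{-1}(U)$ are joined, because $U$ is path connected. So we are done unless $p$ is a cut point. In that case $p$ is the fixed point of some $P\in\PP$, and $\xi\in\Lambda P$.

By Lemma~\ref{lem:EdgeComponent}, each component $U$ is preserved by an edge group $E\le P$, and $E$ is not narrow. Lemmas \ref{lem:Escape} and~\ref{lem:Chain} show that the points of $q^{-1}(U)$ are joined to some point of $\Lambda P-B$. It remains to prove that any two points of $\Lambda P-B$ are joined.

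Suppose $P$ satisfies (a), with convex subspace $Y$. Then $\Lambda P=\partial Y$, and the angular metric of $\partial Y$ is the restriction of that of $\partial X$. Theorem~\ref{thm:Main}, applied to the action of $P$ on $Y$, shows that $\Lambda P-B$ is path connected.

Suppose instead that $P$ satisfies (b), so that an edge group $E_0$ has finite index in $P$. As $E_0$ is infinite, it fixes no parabolic point other than $p$, so its edge is incident to $p$. By Lemma~\ref{lem:EdgeComponent}, the group $E_0$ preserves a component $U_0$ of $M-\{p\}$. For each $\eta\in\Lambda P-B$, the ray $c_\eta$ stays a bounded distance from $E_0o$. So $\eta$ is the limit of $g_no$ for some sequence $(g_n)$ in $E_0$ with bounded steps. By Lemma~\ref{lem:Chain}, every such $\eta$ is joined to the points of $q^{-1}(U_0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:FiniteIndex}]
Hypothesis (b) holds, and each edge group has the same limit set as some $P\in\PP$. If $\Lambda P\subseteq B(\xi,\alpha)$, then $\xi\in\Lambda P$ by Lemma~\ref{lem:TitsFiber}. This contradicts Lemma~\ref{lem:NotInBall}. So no edge group is narrow, and Theorem~\ref{thm:RelHyp} applies.
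\end{proof}

\section{Undecidability}
\label{sec:Undecidable}

No algorithm decides whether a finite presentation defines the trivial group, by the Adian--Rabin theorem \cite[\S IV.4]{LS77}. Given a presentation of a group $Q_0$, we will construct a group $G$ whose boundaries are locally connected exactly when $Q_0$ is trivial. We need the following result on small cancellation over free products.

\begin{thm}[\cite{Pan99,MS17,JW}]
\label{thm:SmallCancellation}
Let $F$ be a free product of finitely many fundamental groups of finite nonpositively curved cube complexes. Let $G$ be the quotient of $F$ by finitely many relators that satisfy $C'(1/20)$ over the free product and are not proper powers. Then the factors embed in $G$, and $G$ is hyperbolic relative to them. Moreover, $G$ acts freely and cocompactly on a $\CAT(0)$ cube complex.
\end{thm}

\subsection{The construction}

Let $y_1,\dots,y_m$ be the generators of $Q_0$. Let $Q$ be the free product of $2m$ copies of $Q_0$, and set
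\[
   w=y_1^{(1)}y_1^{(2)}\,y_2^{(3)}y_2^{(4)}\cdots y_m^{(2m-1)}y_m^{(2m)},
\]
where the superscript indicates the copy. If $Q_0\ne1$, then deleting the trivial letters leaves a cyclically reduced word with at least two syllables. In that case $w^k$ has word length at least $|k|$ for all $k$.

The Rips construction \cite{Rip82} computes an infinite, torsion-free $C'(1/6)$ group $\Gamma$ and a normal subgroup $N=\langle x_1,x_2\rangle$ with $\Gamma/N=Q$. The generators of $\Gamma$ are $x_1$, $x_2$, and lifts of the generators of $Q$. By \cite{Wis04}, the group $\Gamma$ is the fundamental group of a finite nonpositively curved cube complex. So is the one-ended group $P=\Gamma\times\Z$.

Let $\tilde w\in\Gamma$ be a lift of $w$, and let $H\le P$ be generated by
\[
   h_1=(x_1,0),\qquad h_2=(x_2,0),\qquad h_3=(\tilde w,1).
\]
Thus $H$ consists of all pairs $(g,k)$ such that $g$ maps to $w^k$. If $Q_0=1$, then $H=P$. If $Q_0\ne1$, then the word length $|g|_\Gamma$ satisfies
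\begin{equation}
\label{eq:Lipschitz}
   |k|\le|g|_\Gamma \qquad\text{for all } (g,k)\in H .
\end{equation}

Let $L_1$ and $L_2$ be genus two surface groups, and choose nontrivial elements $a\in L_1$ and $b\in L_2$. For $0\le i\le3$, set
\[
   W_i=\prod_{j=100i+1}^{100i+100}a^jb^j ,
\]
and define
\[
   G=(P*L_1*L_2)\big/\bigl\langle\!\bigl\langle\, W_0,\ h_1^{-1}W_1,\ h_2^{-1}W_2,\ h_3^{-1}W_3 \,\bigr\rangle\!\bigr\rangle .
\]

Each syllable from $L_1$ or $L_2$ occurs only once among the relators and their inverses. Hence pieces have at most three syllables, while relators have at least $200$. No relator is a proper power. So Theorem~\ref{thm:SmallCancellation} applies.

In particular $G$ is torsion-free, and each $L_i$ meets every conjugate of $P$ trivially. Since the groups $L_i$ are hyperbolic, $G$ is hyperbolic relative to $P$ alone \cite[Corollary~1.14]{DS05}.

\begin{lem}
\label{lem:Elliptic}
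Suppose $G$ acts without inversions on a tree, and each edge stabilizer lies in a conjugate of $P$. Then $L_1$, $L_2$, and $H$ fix a common vertex. Moreover, $G$ is one-ended.
\end{lem}

\begin{proof}
The one-ended group $L_i$ acts with trivial edge stabilizers, so it fixes a vertex $v_i$. If $v_1\ne v_2$, the ping-pong lemma gives $\langle L_1,L_2\rangle=L_1*L_2$, contrary to the relation $W_0=1$. So $v_1=v_2$. This vertex is fixed by $H$, because $h_i=W_i$ in $G$.

If the edge stabilizers are trivial, then the one-ended group $P$ also fixes a vertex. That vertex must be $v_1$, since the nontrivial subgroup $H$ fixes at most one vertex. Thus $G$ fixes $v_1$. By Stallings' theorem, $G$ is one-ended.
\end{proof}

\subsection{The two alternatives}

Let $X$ be any $\CAT(0)$ space on which $G$ acts geometrically.

\begin{lem}
\label{lem:Trivial}
If $Q_0=1$, then $\partial X$ is locally connected.
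\end{lem}

\begin{proof}
In this case $H=P$, so $G$ is generated by $L_1$ and $L_2$. By Lemma~\ref{lem:Elliptic}, the maximal peripheral splitting is trivial. Now apply Corollary~\ref{cor:FiniteIndex}.
\end{proof}

\begin{lem}
\label{lem:Nontrivial}
If $Q_0\ne1$, then $\partial X$ is not locally connected.
\end{lem}

\begin{proof}
Let $J$ be the quotient of $H*L_1*L_2$ by the four relators above. The group $H$ embeds in $J$ because it embeds in $G$. Comparing presentations gives $G=P*_HJ$. We have $H\ne J$, since $L_1\cap P=1$. We also have $H\ne P$, since the central element $z=(1,1)$ violates \eqref{eq:Lipschitz}. So $G$ splits over $H$. By Theorem~\ref{thm:Narrow}, it is enough to show that $H$ is narrow.

The set $\Min(z)$ splits as $Y\times\R$, and $P$ preserves this product structure \cite[II.6.8]{BH99}. Take the basepoint $o$ in $\Min(z)$. For $h=(g,k)\in P$, let $\ell(h)$ be the distance between the $Y$--coordinates of $o$ and $ho$. For some integer $n$ we have
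\[
   d(o,hz^no)\le\ell(h)+d(o,zo).
\]
The peripheral subgroup $P$ is undistorted in $G$, and $hz^n$ has first coordinate $g$. Hence $|g|_\Gamma\le C_1\bigl(\ell(h)+1\bigr)$ for some constant $C_1$. By \eqref{eq:Lipschitz}, there is $C_2\ge1$ such that
\[
   d(o,ho)\le C_2\bigl(\ell(h)+1\bigr) \qquad\text{for all } h\in H .
\]

It follows that each ray from $o$ to a point of $\Lambda H$ lies in $Y\times\R$ and has speed at least $1/C_2$ in the factor $Y$. Let $\xi$ be an end of the factor $\R$. Then $\Lambda H\subseteq B\bigl(\xi,\pi-\arcsin(1/C_2)\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Undecidable}]
From a presentation of $Q_0$ we can compute a finite presentation of $G$. By Theorem~\ref{thm:SmallCancellation}, some finite nonpositively curved cube complex has fundamental group $G$. We can find one by enumerating all such complexes together with all sequences of Tietze transformations.

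The group $G$ is one-ended by Lemma~\ref{lem:Elliptic}. By Lemmas \ref{lem:Trivial} and~\ref{lem:Nontrivial}, the universal cover of the complex has locally connected boundary if and only if $Q_0$ is trivial. An algorithm as in the statement would therefore solve the triviality problem.
\end{proof}

\end{document}
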